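\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title[Noether's theorem in odd dimension]{Noether's gonality theorem for smooth hypersurfaces of odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

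\begin{abstract}
A smooth plane curve of degree $d\geq 2$ has gonality $d-1$. We prove that $d-1$ is also the degree of irrationality of every smooth complex hypersurface of odd dimension $n$ and degree $d\geq 2n+1$. In even dimension, and in the same range of degrees, the only other possible value is $d-2$, and it can occur only in the presence of a non-zero primitive algebraic class. The lower bounds hold for maps to any variety of geometric genus zero, and in this form the range of degrees is optimal for $n\geq3$. The proof rests on two divisibility properties of first order congruences of lines having foci on a smooth hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

The gonality of a smooth projective curve is the least degree of a non-constant map to $\PP^1$. By a theorem of Max Noether, a smooth plane curve of degree $d\geq2$ has gonality $d-1$ (see \cite{Ha}). No generality assumption on the curve is needed. The purpose of this paper is to prove a statement of the same kind in higher dimension.

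The \emph{degree of irrationality} $\irr(X)$ of an $n$-dimensional variety $X$ is the least degree of a dominant rational map $X\dashrightarrow\PP^n$. Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\geq n+3$. Bastianelli, Cortini and De Poi \cite{BCD} proved that
\[
d-n\leq\irr(X)\leq d-1,
\]
the upper bound being given by projection from a point of $X$. For $d\geq 2n+1$ and $n=2,3$ they showed that $\irr(X)=d-1$ unless $X$ contains certain configurations of rational subvarieties, in which case $\irr(X)=d-2$. Such surfaces exist, and they asked whether such threefolds do. They also conjectured that $\irr(X)=d-1$ for a \emph{very general} $X$ of any dimension $n$ and degree $d\geq 2n+1$. This was proved by Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite[Theorem C]{BDELU}. Lower bounds for very general hypersurfaces of smaller degree can be found in \cite{CS,Fi}. For arbitrary smooth hypersurfaces of dimension $n\geq4$, Chen and Martin \cite[\S2.1]{CM} ask whether $\irr(X)\geq d-2$ when $d$ is large.

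\smallskip
Our main result is that in odd dimension there are no exceptions.

\begin{theorem}\label{theorem ODD}
Let $X\subset\PP^{n+1}$ be any smooth hypersurface of odd dimension $n\geq3$ and degree $d\geq 2n+1$. Then $\irr(X)=d-1$.
\end{theorem}

In particular, the exceptional threefolds of \cite[Theorem 1.4]{BCD} do not exist.

In even dimension the cycles of dimension $n/2$ must be taken into account. We define
\begin{equation}\label{equation NU}
\nu(X):=\gcd\big(d-1,\ \deg A\cdot\deg A'-(A\cdot A')\big),
\end{equation}
where $A$ and $A'$ run over all subvarieties of $X$ of dimension $n/2$, possibly equal, and $(A\cdot A')$ is their intersection number on $X$. For odd $n$ we set $\nu(X):=d-1$.

\begin{theorem}\label{theorem EVEN}
Let $X\subset\PP^{n+1}$ be any smooth hypersurface of even dimension $n\geq2$ and degree $d\geq2n+1$. Then $\irr(X)\in\{d-2,d-1\}$, and $\irr(X)=d-1$ unless $\nu(X)\leq2$. In particular, $\irr(X)=d-1$ if the algebraic classes in $H^n(X,\QQ)$ are all proportional to the class of a linear section.
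\end{theorem}

This answers the question of \cite{CM} for all $d\geq 2n+1$, and it replaces the words ``very general'' in the formula of \cite{BDELU} with a condition of Noether--Lefschetz type. The value $d-2$ is attained for every even $n$ and every $d\geq 2n+1$ (Example \ref{example FERMAT}).

Both theorems follow from a statement in which the target need not be rational.

\begin{theorem}\label{theorem MAPS}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of dimension $n\geq2$ and degree $d\geq2n+1$. Let $f\colon X\dashrightarrow Y$ be a dominant rational map to a smooth projective $n$-fold with $H^0(Y,K_Y)=0$. Then $\deg f\geq d-2$. If equality holds, then $n$ is even and $\nu(X)\leq2$.
\end{theorem}

For every $n\geq3$ this statement is false in degree $d=2n$ (Example \ref{example RANGE}). We do not determine $\irr(X)$ for $d\leq 2n$. Nor do we classify the hypersurfaces of even dimension $n\geq4$ with $\irr(X)=d-2$: the condition $\nu(X)\leq2$ is only proved to be necessary.

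\smallskip
The first step of the proof is taken from \cite{BCD}, which builds on \cite{LP,Mu}. The fibers of a map of degree $d-\delta\leq d-2$ lie on the lines of a first order congruence, and the general line of this congruence meets $X$ in $\delta$ further points, which belong to the fundamental locus. At this stage \cite{BCD} uses the classification of congruences in $\PP^3$ and $\PP^4$, while \cite{BDELU} bounds the gonality of curves on a very general hypersurface. We use the following theorem instead. The integer $\delta$ is defined precisely in \eqref{equation FOCI}.

\begin{theorem}\label{theorem DIVISIBILITY}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of dimension $n\geq2$ and degree $d\geq n+2$. Suppose that the general line of a first order congruence meets $X$ with total multiplicity $\delta\geq2$ at its foci. Then $\delta\leq n$, and
\begin{itemize}
\item[(i)] $\binom{d-2}{\delta-2}$ divides $\delta(\delta-1)$;
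\item[(ii)] $\nu(X)$ divides $\delta(\delta-1)$.
\end{itemize}
\end{theorem}

It is classical that the lines of a first order congruence can be recognized by the way they meet the fundamental locus (see \cite[\S1]{DP}). We impose this incidence condition on maps from finite subschemes of $\PP^1$, rather than on lines. This writes the order of the congruence, up to a factorial, as the value of a class in $H^{2n}(X^j)$ on the variety of $j$-tuples collinear with a fixed point, however singular the fundamental locus may be. Assertion (i) then follows from the Lefschetz hyperplane theorem. For (ii) we take $j=2$ and show that the class is a combination of products of algebraic cycles, modulo hyperplane classes. This excludes any contribution from the cohomology of $X$ of odd degree. The product formula is similar in spirit to the multisingularity formulas of Kazarian \cite{Ka} and Ohmoto \cite{Oh}, but we prove it directly by a homotopy.

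\smallskip
Section \ref{section CONGRUENCES} describes a first order congruence near the foci of a general line. Section \ref{section COUNTING} contains the proof of Theorem \ref{theorem DIVISIBILITY}. In Section \ref{section IRRATIONALITY} we deduce the other theorems and give the examples.

\begin{notation}
We work over $\CC$. We let $V$ be a vector space of dimension $n+2$, with $n\geq 2$, and $\PP^{n+1}$ is the space of lines in $V$. (The ambient space is called $\PP^n$ in \cite{BCD}, whose statements we number as in the arXiv version.) The smooth hypersurface $X$ has equation $F$, degree $d$ and hyperplane class $h$, and $\widehat X:=\{x\in V\smallsetminus\{0\}\mid F(x)=0\}$. On $X^j$, the pullback of $h$ from the $i$-th factor is $h_i$.

Cohomology has integer coefficients unless otherwise stated. By the Lefschetz hyperplane theorem and Poincar\'e duality, $H^*(X)$ is torsion free, it is spanned by powers of $h$ in degrees less than $n$, and it is spanned over $\QQ$ by powers of $h$ in all degrees other than $n$. We use equivariant Chow groups as in \cite{EG}, and refined pullbacks and cycle classes as in \cite[Chapters 8 and 19]{Fu}.
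\end{notation}

\section{First order congruences of lines in $\PP^{n+1}$}\label{section CONGRUENCES}

Let $B_0$ be an irreducible $n$-dimensional subvariety of the Grassmannian of lines in $\PP^{n+1}$. Let $B\to B_0$ be a desingularization which is an isomorphism over the smooth locus. We denote by $\ell_b$ the line given by $b\in B$, and we set
\[
\Lambda:=\{(b,x)\in B\times\PP^{n+1}\mid x\in\ell_b\},\qquad \phi\colon\Lambda\longrightarrow\PP^{n+1},\quad (b,x)\longmapsto x.
\]
We say that $B$ is a \emph{first order congruence} if $\phi$ is birational, and we assume this in the present section and in the next one.

Sending a general point to the line of the congruence through it defines a rational map $\psi\colon\PP^{n+1}\dashrightarrow B_0$. In Pl\"ucker coordinates, $\psi$ is given by forms $G_\alpha$ of some degree $r$ without common factor. Let $\Sigma$ be the scheme defined by the $G_\alpha$, so that $\dim\Sigma\leq n-1$. Every point $x\notin\Sigma$ lies on the line $\psi(x)$.

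Since $\psi\circ\phi$ is a morphism, $E:=\phi^{-1}(\Sigma)$ is a Cartier divisor, and all its components are contracted by $\phi$. Over the smooth locus of $B_0$, the map $\phi$ is \'etale outside $E$, because $x\mapsto(\psi(x),x)$ inverts it.

Let $\ell$ be a general line of the congruence, identified with a fiber of $\Lambda\to B$. It meets $E_{\mathrm{red}}$ transversally at smooth points, which we call the \emph{foci} of $\ell$. For a focus $q$, let $E_q$ be the component of $E_{\mathrm{red}}$ through $q$. Let $\mu_q\geq1$, $\kappa_q\geq1$ and $e_q\geq0$ be the multiplicities of $E_q$ in $E$, in the ramification divisor of $\phi$, and in $\phi^*X$, respectively. As $\ell$ is general, $e_q$ is the intersection multiplicity of $\ell$ and $X$ at $q$. We have
\begin{equation}\label{equation FOCI}
\sum_q\mu_q=r,\qquad\sum_q\kappa_q=n,\qquad\text{and we set}\quad\delta:=\sum_q e_q .
\end{equation}
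The first equality holds because $\psi$ is constant on $\ell$. The second follows from $K_\Lambda\cdot\ell=-2$ and $K_{\PP^{n+1}}\cdot\ell=-n-2$.

\begin{lemma}\label{lemma TANGENT}
If $d\geq n+2$, then $e_q\leq1$ for every focus $q$. In particular $\delta\leq n$.
\end{lemma}
\begin{proof}
Suppose that $e_q\geq2$. Then $x\in X$ and $\ell_b$ lies in the tangent hyperplane of $X$ at $x$ for general $(b,x)\in E_q$, and hence for all $(b,x)\in E_q$. Let $Q$ be the universal quotient bundle on $B$, of rank $n$. As $X$ is smooth, $dF$ induces a surjection $Q|_{E_q}\to\phi^*\cO(d-1)|_{E_q}$. Therefore $d-1$ divides $\int_{E_q}c_n(Q)$.

On the other hand, $\int_Bc_n(Q)=1$, since this number counts the lines of $B$ through a general point. So $\int_{E_q}c_n(Q)$ is the degree of $E_q\to B$, which lies between $1$ and $n$ by \eqref{equation FOCI}. This contradicts $d-1>n$.
\end{proof}

We now fix a general vector $v\in V$ and a decomposition $V=V_0\oplus\CC v$. Thus $[v]\notin X\cup\Sigma$, and the line $\ell=\ell_{b_0}$ of the congruence through $[v]$ is general. We parameterize $\ell\smallsetminus\{[v]\}$ by
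\[
u_0(t)=w_0+tv,\qquad w_0\in V_0,
\]
and we regard the foci as points of $\Aff^1$. Let $\hat\phi\colon\widehat\Lambda\to V\smallsetminus\{0\}$ and $\widehat E_q\subset\widehat\Lambda$ be obtained from $\phi$ and $E_q$ by base change. The map $u_0$ lifts to $\tilde u_0=(b_0,u_0)\colon\Aff^1\to\widehat\Lambda$. Fix $N>r+n$, and let $\cP$ be the space of polynomial maps $\Aff^1\to V$ of degree less than $N$.

The next lemma is a local form of the standard computation of the codimension of the arcs through an exceptional divisor (cf. \cite{DL,ELM}).

\begin{lemma}\label{lemma LOCAL}
Let $q$ be a focus of $\ell$, and set $\mu=\mu_q$ and $\kappa=\kappa_q$. Near $(\mu q,u_0)$, the set
\[
S_q:=\{(D,u)\in\Sym^\mu\Aff^1\times\cP\mid G_\alpha(u)|_D=0\text{ for all }\alpha\}
\]
is a complex submanifold of codimension $\mu+\kappa$ with the following properties.
\begin{itemize}
\item[(a)] For $(D,u)\in S_q$ we have $D=\mu q'$ for a single point $q'$, and $[u(q')]\in\phi(E_q)$.
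\item[(b)] Write a tangent vector to $S_q$ at $(\mu q,u_0)$ as $(\dot q,\dot u)$, where $\dot q$ is the variation of $q'$. Then $\dot u+\dot q\,v=d\hat\phi(\zeta)$ for a germ $\zeta$ at $q$ of a section of $\tilde u_0^*T_{\widehat\Lambda}$ such that $\zeta(q)$ is tangent to $\widehat E_q$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $(D,u)\in S_q$ be close to $(\mu q,u_0)$. Divide the polynomials $G_\alpha(u)$ by the monic equation of $D$. The quotients depend continuously on $(D,u)$, so they have no common zero on a fixed small disc around $q$. Hence $u$ lifts on this disc to a holomorphic map $\tilde u=(\psi\circ u,u)$ to $\widehat\Lambda$, which depends continuously on $(D,u)$, and $D=\mu\,\tilde u^*\widehat E_q$. Since $\tilde u_0$ meets $\widehat E_q$ once and transversally, so does $\tilde u$. This proves (a).

Let $C:=\{u\in\cP\mid(\mu q,u)\in S_q\}$. By (a), the set $S_q$ consists locally of the pairs $\big(\mu q',\,c(t-q'+q)\big)$ with $c\in C$. We identify $\cP$ with the space of arcs in $V$ modulo $(t-q)^N$. Let $\widetilde C$ be the manifold of arcs $\tilde u$ in $\widehat\Lambda$ modulo $(t-q)^N$ which are close to $\tilde u_0$ and satisfy $\tilde u(q)\in\widehat E_q$. Composition with $\hat\phi$ gives a holomorphic map $\Phi\colon\widetilde C\to\cP$ with image in $C$. The image of $d\Phi$ at $\tilde u$ is the reduction modulo $(t-q)^N$ of the submodule
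\[
M_{\tilde u}:=\{d\hat\phi(\zeta)\mid\zeta\in(\tilde u^*T_{\widehat\Lambda})_q,\ \zeta(q)\text{ tangent to }\widehat E_q\}\subset V\otimes\CC\{t-q\}.
\]
As $\tilde u$ is transversal to $\widehat E_q$, the determinant of $d\hat\phi$ vanishes to order $\kappa$ along $\tilde u$. So $M_{\tilde u}$ has colength $\kappa+1$, and in particular it contains all multiples of $(t-q)^N$. Thus $d\Phi$ has a cokernel of constant dimension $\kappa+1$.

By the constant rank theorem, $\Phi$ maps a small neighborhood of $\tilde u_0$ onto a submanifold of codimension $\kappa+1$. This submanifold contains a neighborhood of $u_0$ in $C$, because the lift $u\mapsto\tilde u$ is continuous. Hence $C$ is a manifold near $u_0$, with tangent space $M_{\tilde u_0}\cap\cP$. It follows that $S_q$ is a manifold of codimension $(\mu-1)+(\kappa+1)$. Finally, (b) follows by differentiating $u(t)=c(t-q'+q)$.
\end{proof}

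\section{Congruences with foci on a smooth hypersurface}\label{section COUNTING}

In this section we keep the hypotheses of Theorem \ref{theorem DIVISIBILITY}. We fix an integer $j$ with $2\leq j\leq\delta$ and we set $k:=r-j$. By Lemma \ref{lemma TANGENT} and \eqref{equation FOCI} we have $k\geq0$.

Let $s,t$ be homogeneous coordinates on $\PP^1$, with $\Aff^1=\{s=1\}$. For an effective divisor $D$ on $\PP^1$ we set $V_D:=H^0(D,V\otimes\cO_D(1))$. Any form on $V$ can be evaluated on an element of $V_D$. For $p=(p_1,\dots,p_j)\in\Aff^j$ we denote by $P$ the divisor $p_1+\dots+p_j$. We view $\PP^k$ as the space of effective divisors $R$ of degree $k$ on $\PP^1$, and we define
\begin{align*}
\cJ&:=\{(p,u)\mid u\in V_P,\ F(u)=0,\ u(p_i)\neq0\text{ for all }i\},\\
\cA&:=\{(p,R,u)\mid R\in\PP^k,\ u\in V_{P+R},\ (p,u|_P)\in\cJ\},\\
Z&:=\{(p,R,u)\in\cA\mid G_\alpha(u)=0\text{ for all }\alpha\}.
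\end{align*}
Since $X$ is smooth, the partial derivatives of $F$ evaluated on $u$ have no common zero on $P$. So the differential of $u\mapsto F(u)\in H^0(\cO_P(d))$ is surjective along $\cJ$, and $\cJ\to\Aff^j$ is smooth of relative dimension $j(n+1)$. The map $\cA\to\cJ\times\PP^k$ is an affine bundle of rank $k(n+2)$. Let
\[
\ev\colon\cJ\longrightarrow X^j,\qquad(p,u)\longmapsto\big([u(p_1)],\dots,[u(p_j)]\big).
\]

The group $\TT=\CC^*$ acts on all these spaces by $p\mapsto\lambda p$ and $(\lambda u)(s,t)=u(\lambda s,t)$. It multiplies the vectors $u(p_i)=u(1,p_i)$ by $\lambda$, so $\ev$ is invariant. Let $\eta$ be the equivariant first Chern class of the representation of weight one. Since $u(p_i)$ is a nowhere vanishing section of weight one of the pullback of $\cO_X(-1)$, we have
\begin{equation}\label{equation ETA}
\ev^*h_1=\dots=\ev^*h_j=\eta\quad\text{in }\CH^1_\TT(\cJ).
\end{equation}

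Let $\Gamma$ be the sum, with all coefficients equal to one, of the irreducible components of $Z$ having codimension exactly $n+k$ in $\cA$. This cycle is $\TT$-invariant, and its class is the pullback of a class in $\CH^{n+k}_\TT(\cJ\times\PP^k)$. Pushing the latter forward to $\cJ$, we obtain a class
\[
\gamma\in\CH^n_\TT(\cJ).
\]

We shall evaluate $\gamma$ on the lines through $[v]$. Consider the scheme
\[
\widehat W_j:=\Big\{(w,p)\in(V_0\smallsetminus\{0\})\times\Aff^j\ \Big|\ \prod_i(t-p_i)\text{ divides }F(w+tv)\Big\},
\]
on which $\TT$ acts freely by scaling, and let $W_j:=\widehat W_j/\TT$. The leading coefficient of $F(w+tv)$ is the non-zero constant $F(v)$. Hence, with the same definition for smaller indices, $W_0=\PP^n$, $W_1=X$, and $W_i\to W_{i-1}$ is finite and flat of degree $d-i+1$. In particular $W_j$ is projective of pure dimension $n$. We pull back classes from $\cJ$ to $W_j$ by the equivariant map $(w,p)\mapsto\big(p,(sw+tv)|_P\big)$.

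\begin{proposition}\label{proposition COUNT}
We have $\displaystyle\int_{W_j}\gamma=\frac{\delta!}{(\delta-j)!}$.
\end{proposition}
\begin{proof}
Consider the equivariant map
\[
\sigma\colon\widehat W_j\times\PP^k\longrightarrow\cA,\qquad(w,p,R)\longmapsto\big(p,R,(sw+tv)|_{P+R}\big).
\]
By base change, $\int_{W_j}\gamma$ is the degree of $\sigma^*[\Gamma]$ on the projective scheme $(\widehat W_j\times\PP^k)/\TT$, of dimension $n+k$. We shall show that $\sigma^{-1}(Z)$ consists of $\delta!/(\delta-j)!$ orbits, that $Z$ is a manifold of codimension $n+k$ near their images, and that $\sigma$ is transversal to it. This proves the proposition.

Let $(w,p,R)\in\sigma^{-1}(Z)$. The binary forms $G_\alpha(sw+tv)$ have degree $r$, they vanish on a divisor of degree $r$, and they are not all zero. So they are proportional, and $\psi$ is constant on the line joining $[w]$ and $[v]$. Since $x$ lies on $\psi(x)$, this line is $\ell$. Up to the action of $\TT$ we thus have $w=w_0$ and $P+R=D_0:=\sum\mu_qq$. By Lemma \ref{lemma TANGENT}, the greatest common divisor of $D_0$ and $X\cdot\ell$ consists of $\delta$ distinct points. Therefore $p$ is an arbitrary ordered choice of $j$ distinct points among these. This gives the number of orbits. The $p_i$ are simple roots of $F(w_0+tv)$, so $\widehat W_j$ is smooth at $(w_0,p)$, with $w$ as local coordinates.

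Let $\cA^+$ be the space of pairs $(D,u)$ with $\deg D=r$ and $u\in V_D$, and let $Z^+\subset\cA^+$ be the set where all the $G_\alpha(u)$ vanish. Near $D_0$, a divisor splits into clusters around the foci. Restricting one polynomial to each cluster gives a submersion from an open subset of $\prod_q(\Sym^{\mu_q}\Aff^1\times\cP)$ onto a neighborhood of $(D_0,u_0)$ in $\cA^+$. The preimage of $Z^+$ is $\prod_qS_q$. By Lemma \ref{lemma LOCAL} and \eqref{equation FOCI}, the set $Z^+$ is there a manifold of codimension $r+n$.

Near $\sigma(w_0,p,R)$, the natural map $\cA\to\cA^+$ induces a bijection $Z\to Z^+$ with holomorphic inverse. Indeed, by Lemma \ref{lemma LOCAL}(a), each $p_i$ must be the point $q'$ supporting its cluster. Conversely, with this choice the condition $F(u(p_i))=0$ holds automatically, because $\phi(E_q)\subset X$ for the corresponding focus. As $\dim\cA=\dim\cA^+-j$, we conclude that $Z$ is locally a manifold of codimension $r+n-j=n+k$.

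It remains to prove transversality. Since $\dim(\widehat W_j\times\PP^k)=n+k+1$, it suffices to show that a tangent vector $(\dot w,\dot p,\dot R)$ whose image is tangent to $Z$ is tangent to the $\TT$-orbit. By Lemma \ref{lemma LOCAL}(b), at each focus we can write
\begin{equation}\label{equation LIFT}
\dot w+\dot q\,v=d\hat\phi(\zeta_q),\qquad\zeta_q(q)\text{ tangent to }\widehat E_q.
\end{equation}
The map of normal bundles $T_{b_0}B\otimes\cO_\ell=N_{\ell/\Lambda}\to N_{\ell/\PP^{n+1}}$ is an isomorphism away from the foci. By \eqref{equation LIFT}, the section of $N_{\ell/\PP^{n+1}}$ defined by $s\dot w$ lifts at the foci too. So it comes from a global section of the trivial bundle $N_{\ell/\Lambda}$. This section vanishes at $[v]$, which is not a focus, and hence it is zero. Thus $\dot w\in\CC w_0$, and after subtracting a vector tangent to the orbit we may assume that $\dot w=0$. Then $\dot p=0$, and \eqref{equation LIFT} gives $\zeta_q=\dot q\,\tilde u_0'$. As $\tilde u_0$ is transversal to $\widehat E_q$, we get $\dot q=0$ for all $q$. Hence $\dot R=0$.
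\end{proof}

We now show that $\gamma$ comes from $X^j$.

\begin{lemma}\label{lemma SURJECTIVE}
The map $\ev^*\colon\CH^*(X^j)\to\CH^*_\TT(\cJ)$ is surjective.
\end{lemma}
\begin{proof}
Its image is a subring, which contains $\eta$ by \eqref{equation ETA}. For a partition $\pi$ of $\{1,\dots,j\}$ into $m$ blocks, let $\cJ_\pi\subset\cJ$ be the locus where $p_a=p_b$ whenever $a$ and $b$ are in the same block. Let $\cJ_\pi^\circ\subset\cJ_\pi$ be the open subset where there are no further coincidences. As $\cJ\to\Aff^j$ is smooth, $\cJ_\pi$ is cut out transversally by $j-m$ functions $p_a-p_b$ of weight one. So its class is $\eta^{j-m}$.

Let $U\subset\Aff^m$ be the set of $m$-tuples of distinct points. The stratum $\cJ_\pi^\circ$ is the product of $U$ and of $m$ jet spaces of the smooth variety $\widehat X$. Hence it is an iterated equivariant affine bundle over $U\times\widehat X^m$. The latter is an invariant open subset of an equivariant vector bundle over $X^m$, on which $\TT$ acts trivially. Therefore $\CH^*(X^m)[\eta]$ surjects onto $\CH_\TT^*(\cJ^\circ_\pi)$. So every class on $\cJ_\pi^\circ$ is the restriction of a class $\theta$ in the image of $\ev^*$. The pushforward of $\theta|_{\cJ_\pi}$ to $\cJ$ is $\eta^{j-m}\theta$, which is again in the image. By the localization sequence, these pushforwards generate $\CH^*_\TT(\cJ)$.
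\end{proof}

The next proposition is responsible for the difference between odd and even dimension.

\begin{proposition}\label{proposition PRODUCT}
Let $j=2$, and let $\xi\in\CH^n(X\times X)$ satisfy $\ev^*\xi=\gamma$. Then there is an integral combination $\xi_0$ of products $A\times A'$ of subvarieties of $X$, with $\dim A+\dim A'=n$, such that $\xi-\xi_0$ pulls back to zero in $H^{2n}(\widehat X\times\widehat X)$.
\end{proposition}
\begin{proof}
We forget the action of $\TT$ and restrict to the fibers $\cJ_p$, $\cA_p$, $Z_p$ over a point $p$ with $p_1\neq p_2$. The affine group of $\Aff^1$ acts on $\cA$ preserving $Z$, and it acts simply transitively on such points $p$. So $\Gamma$ restricts to the sum $\Gamma_p$ of the components of $Z_p$ of codimension $n+k$. After a linear change of the coordinates $s,t$, we may assume that $P=0+\infty$. Then $\cJ_p=\widehat X\times\widehat X$, with coordinates $x=u(1,0)$ and $y=u(0,1)$.

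Fix a Hermitian norm on $V$, and let $K\subset\widehat X$ be the set of unit vectors. It is a compact deformation retract of $\widehat X$. By the definition of $\gamma$, the pullback of $\xi$ to $K\times K$ is the integral along $\PP^k$ of $\rho^*[\Gamma_p]$, where
\[
\rho\colon K\times K\times\PP^k\longrightarrow\cA_p
\]
is any \emph{continuous} section of the affine bundle $\cA_p\to\cJ_p\times\PP^k$. Here $[\Gamma_p]$ may be viewed as a cohomology class with support in $Z_p$. We shall choose $\rho$ so that it meets $Z_p$ only when $R$ is concentrated near $0$ and $\infty$.

Let $\widehat\Sigma\subset V$ be the set of common zeros of the $G_\alpha$. As $\dim\Sigma\leq n-1$, there is a line in $\PP^{n+1}$ disjoint from $\Sigma$. So we can choose $v_1,v_2\in V$ such that
\begin{equation}\label{equation DISTANCE}
\mathrm{dist}\big(c_1v_1+c_2v_2,\widehat\Sigma\big)\geq10\sqrt{|c_1|^2+|c_2|^2}\quad\text{for all }c_1,c_2\in\CC.
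\end{equation}
Consider the discs $U_0=\{|t/s|<1/2\}$ and $U_\infty=\{|s/t|<1/2\}$, and the disjoint open sets
\[
\Omega_i:=\Sym^iU_0\times\Sym^{k-i}U_\infty\subset\PP^k,\qquad0\leq i\leq k.
\]
For $D=P+R$, the pairs $g_1,g_2\in H^0(\cO_D(-1))$ with $sg_1+tg_2=1$ form a non-empty affine space, since $s$ and $t$ have no common zero. As $R$ varies we get an affine bundle over $\PP^k$. On a neighborhood of the closure of $\bigcup\Omega_i$ it has a distinguished section, equal to $(1/s,0)$ on the part of $D$ near $0$, and to $(0,1/t)$ on the part near $\infty$. By a partition of unity, there is a continuous section $(g_1,g_2)$ over $\PP^k$ which agrees with this one on $\bigcup\Omega_i$. We define $\rho$ by
\[
u=sx+ty+st\,(g_1v_1+g_2v_2)\in V_D .
\]
It is a section, since $u(1,0)=x$ and $u(0,1)=y$.

Suppose that $\rho(x,y,R)\in Z_p$. Let $(s,t)$ represent a point of $D$, with $|s|^2+|t|^2=1$. At this point $u\in\widehat\Sigma$, and $|g_1|^2+|g_2|^2\geq1$ by the Cauchy--Schwarz inequality. So \eqref{equation DISTANCE} gives $10|st|\leq\|sx+ty\|\leq\sqrt2$, and hence $|t/s|\leq1/4$ or $|s/t|\leq1/4$. Thus $\rho^*[\Gamma_p]$ is a sum of compactly supported classes on the open sets $K\times K\times\Omega_i$.

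On $K\times K\times\Omega_i$, the section $\rho$ is the case $\tau=1$ of the family of sections
\[
u=\begin{cases}
sx+t(v_1+\tau y)&\text{on }D\cap U_0,\\
ty+s(v_2+\tau x)&\text{on }D\cap U_\infty,
\end{cases}
\qquad0\leq\tau\leq1.
\]
By \eqref{equation DISTANCE}, if the first expression lies in $\widehat\Sigma$, then $10|t|\leq|s|+|t|$, that is $|t/s|\leq1/9$. The same holds symmetrically for the second. So the preimage of $Z_p$ stays in a fixed compact set during the homotopy, and we may compute our compactly supported class at $\tau=0$.

At $\tau=0$ everything is a product. Namely, define the smooth variety
\[
\cA_i:=\{(R_0,u)\mid R_0\in\Sym^i\Aff^1,\ u\in V_{0+R_0},\ u(1,0)\in\widehat X\}.
\]
Let $Z_i\subset\cA_i$ be the set where all the $G_\alpha(u)$ vanish, and let $\Gamma_{i,c}$ be the sum of its components of codimension $c$. Define $\cA'_{k-i}$, $Z'_{k-i}$ and $\Gamma'_{k-i,c}$ in the same way at $\infty$. Over $\Omega_i$ we have $\cA_p=\cA_i\times\cA'_{k-i}$ and $Z_p=Z_i\times Z'_{k-i}$. The irreducible components of a product are the products of the components, and taking the sum of the components of a given codimension commutes with restriction to analytic open subsets. Hence, over $\Omega_i$,
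\[
\Gamma_p=\sum_{c+c'=n+k}\Gamma_{i,c}\times\Gamma'_{k-i,c'}.
\]
The section at $\tau=0$ is the restriction of $\rho_i\times\rho'_{k-i}$, where $\rho_i$ is the algebraic morphism
\[
\rho_i\colon\widehat X\times\Sym^i\Aff^1\longrightarrow\cA_i,\qquad(x,R_0)\longmapsto\big(R_0,(sx+tv_1)|_{0+R_0}\big),
\]
and $\rho'_{k-i}$ is defined likewise by $ty+sv_2$.

For some $\alpha$, the polynomial $G_\alpha(x+tv_1)$ has the non-zero constant leading coefficient $G_\alpha(v_1)$. So $\rho_i^{-1}(Z_i)$ is finite over $\widehat X$. The refined pullback of $\Gamma_{i,c}$ by $\rho_i$ can therefore be pushed forward to a class $a_{i,c}\in\CH^{c-i}(\widehat X)$. By the estimate above, the part of $\rho_i^{-1}(Z_i)$ over $K$ lies in $K\times\Sym^iU_0$. Hence the integral of $\rho_i^*[\Gamma_{i,c}]$ along $\Sym^iU_0$ is the restriction to $K$ of the cohomology class of $a_{i,c}$. We obtain classes $a'_{k-i,c'}$ in the same way, and we conclude that the pullback of $\xi$ to $H^{2n}(K\times K)=H^{2n}(\widehat X\times\widehat X)$ is
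\[
\sum_{i=0}^k\ \sum_{c+c'=n+k}a_{i,c}\times a'_{k-i,c'} .
\]
Since $\CH^*(X)\to\CH^*(\widehat X)$ is surjective, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem DIVISIBILITY}]
The bound $\delta\leq n$ is in Lemma \ref{lemma TANGENT}. By Proposition \ref{proposition COUNT} and Lemma \ref{lemma SURJECTIVE}, for $2\leq j\leq\delta$ there is a class $\xi\in\CH^n(X^j)$ with $\ev^*\xi=\gamma$, and
\begin{equation}\label{equation MAIN}
\int_{W_j}\ev^*\xi=\frac{\delta!}{(\delta-j)!}.
\end{equation}

(i) Take $j=\delta$. By the K\"unneth formula, the cohomology class of $\xi$ is a sum of products $\beta_1\times\dots\times\beta_\delta$ of integral homogeneous classes of total degree $2n$. In each product at most two factors have degree $\geq n$, and all the others are integral multiples of powers of $h$. By \eqref{equation ETA}, the pullback of such a product to $W_\delta$ is the pullback of an integral class under one of the maps $W_\delta\to W_2$ which keep two of the points $p_i$. These maps have degree $(d-2)!/(d-\delta)!$. By \eqref{equation MAIN} this number divides $\delta!$. Dividing by $(\delta-2)!$ we obtain (i).

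(ii) Take $j=2$. Let $\Delta\subset X\times X$ be the diagonal and let $\Theta:=\sum_{i=0}^nh_1^ih_2^{n-i}$. The fiber square $X\times_{\PP^n}X$ of the projection from $[v]$ has class $\Theta$, and its cycle is the sum of $\Delta$ and of the image of $[W_2]$. So \eqref{equation MAIN} reads
\begin{equation}\label{equation TWO POINTS}
\xi\cdot(\Theta-\Delta)=\delta(\delta-1).
\end{equation}
The class of the diagonal of $\PP^{n+1}$ restricts on $X\times X$ to $h_1\Theta=h_2\Theta$. By the excess intersection formula, this restriction also equals $d\,h_1\Delta=d\,h_2\Delta$. Let $I$ be the ideal generated by $h_1$ and $h_2$ in $H^*(X\times X,\QQ)$. It follows that every integral class $\beta$ of degree $2n$ lying in $I$ satisfies
\begin{equation}\label{equation IDEAL}
\beta\cdot(\Theta-\Delta)=(d-1)\,(\beta\cdot\Delta)\equiv0\pmod{d-1}.
\end{equation}

By the Gysin sequence and the K\"unneth formula, $I$ is the kernel of the pullback to $H^*(\widehat X\times\widehat X,\QQ)$. So \eqref{equation IDEAL} applies to the class $\xi-\xi_0$ of Proposition \ref{proposition PRODUCT}. It also applies to the terms $A\times A'$ of $\xi_0$ with $\dim A\neq n/2$, because then the classes of $A$ and $A'$ are rational multiples of powers of $h$. For the remaining terms we have
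\[
(A\times A')\cdot(\Theta-\Delta)=\deg A\cdot\deg A'-(A\cdot A').
\]
By \eqref{equation NU} and \eqref{equation TWO POINTS}, we conclude that $\nu(X)$ divides $\delta(\delta-1)$.
\end{proof}

\section{Degree of irrationality of hypersurfaces}\label{section IRRATIONALITY}

We shall use the following case of \cite[Theorem 2.5]{BCD}. That theorem concerns correspondences with null trace, and the trace is null here because it takes values in $H^0(Y,K_Y)$.

\begin{theorem}[Bastianelli--Cortini--De Poi]\label{theorem BCD}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\geq n+3$, and let $Y$ be a smooth projective $n$-fold with $H^0(Y,K_Y)=0$. Let $C\subset Y\times X$ be an irreducible $n$-dimensional subvariety dominating both factors, of degree $m$ over $Y$. Then $m\geq d-n$. If $m\leq2d-2n-3$, the general fiber of $C\to Y$ consists of collinear points of $X$.
\end{theorem}

For $Y=\PP^n$ the next lemma is contained in \cite[Theorem 4.3]{BCD}. The same argument applies to our targets, and we include it for completeness.

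\begin{lemma}\label{lemma REDUCTION}
Let $f\colon X\dashrightarrow Y$ be as in Theorem \ref{theorem MAPS}, of degree $m\leq d-2$. Then the general fibers of $f$ span the lines of a first order congruence, for which $\delta=d-m$.
\end{lemma}
\begin{proof}
Since $d\geq2n+1$ and $n\geq2$, we have $d\geq n+3$ and $m\leq2d-2n-3$. By Theorem \ref{theorem BCD} applied to the graph of $f$, the general fiber of $f$ spans a line, and $m\geq d-n>d/2$. This line is not contained in $X$, because $X$ is of general type and so is not covered by lines. As $2m>d$, it contains only one general fiber of $f$. Thus $Y$ maps birationally onto a subvariety $B_0$ of the Grassmannian. Define $B$, $\Lambda$ and $\phi$ as in Section \ref{section CONGRUENCES}. Then $H^0(B,K_B)=0$, and $\phi$ is surjective because its image is irreducible and contains $X$ strictly.

The divisor $\phi^*X$ has degree $d$ over $B$. The graph of $f$ gives a component $X'$ of it, which maps birationally to $X$ and has degree $m$ over $B$. Its multiplicity is one, as $2m>d$. Suppose that another component dominates $X$. It is not a union of fibers of $\Lambda\to B$, so it dominates $B$, with degree at most $d-m\leq n<d-n$. This contradicts Theorem \ref{theorem BCD}. Therefore
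\[
(\deg\phi)\,X=\phi_*\phi^*X=X,
\]
and $\phi$ is birational. The components of $\phi^*X-X'$ are contracted by $\phi$, so those which dominate $B$ lie in $E$, whereas $X'$ does not. Hence $\delta=d-m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem MAPS}]
Suppose that $\deg f=d-\delta$ with $\delta\geq2$. By Lemma \ref{lemma REDUCTION} we may apply Theorem \ref{theorem DIVISIBILITY}. In particular $\delta\leq n$, so that $d\geq2\delta+1$.

If $\delta\geq4$, then $2\leq\delta-2\leq d-4$, and
\[
\binom{d-2}{\delta-2}\geq\binom{d-2}{2}\geq(2\delta-1)(\delta-1)>\delta(\delta-1),
\]
which contradicts (i). If $\delta=3$, then $d\geq7$ and $d-2$ divides $6$ by (i). So $d=8$, and hence $n=3$. But then $\nu(X)=7$ does not divide $6$, which contradicts (ii).

Thus $\delta=2$, and $\nu(X)$ divides $2$ by (ii). For odd $n$ we have $\nu(X)=d-1>2$, so $n$ is even.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theorem ODD} and \ref{theorem EVEN}]
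Projection from a point of $X$ gives $\irr(X)\leq d-1$, and Theorem \ref{theorem MAPS} with $Y=\PP^n$ gives the lower bounds. For the last assertion of Theorem \ref{theorem EVEN}, suppose that all algebraic classes in $H^n(X,\QQ)$ are proportional to $h^{n/2}$. Then $\deg A\cdot\deg A'=d\,(A\cdot A')$ for all $A$ and $A'$ in \eqref{equation NU}. Hence $\nu(X)=d-1>2$.
\end{proof}

We conclude by showing that neither the bound $d-2$ nor the range of degrees in Theorem \ref{theorem MAPS} can be improved.

\begin{example}\label{example FERMAT}
Let $n$ be even, let $d\geq2n+1$, and suppose that $X$ contains two disjoint linear spaces $L$ and $L'$ of dimension $n/2$. As observed at the end of \cite{BCD}, the lines meeting both form a first order congruence, which gives a map $X\dashrightarrow L\times L'$ of degree $d-2$. By Theorem \ref{theorem EVEN}, $\irr(X)=d-2$.

The Fermat hypersurface $x_0^d+\dots+x_{n+1}^d=0$ of even dimension contains the disjoint spaces $\{x_{2i}=\omega x_{2i+1}\text{ for all }i\}$, where $\omega^d=-1$. So for $d\geq2n+1$ the Fermat hypersurface has degree of irrationality $d-2$ if $n$ is even, and $d-1$ if $n$ is odd.
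\end{example}

\begin{example}\label{example RANGE}
Let $n\geq3$ and $d=2n$. Let $g(x_1,\dots,x_{n+1})$ define a smooth hypersurface of degree $2n$ in $\PP^n$, and let $X\subset\PP^{n+1}$ be the smooth hypersurface $x_0^{2n}=g$. The double cover $Y=\{y^2=g\}$ of $\PP^n$ is smooth, and $K_Y$ is the pullback of $\cO_{\PP^n}(-1)$. Setting $y=x_0^n$ defines a morphism $X\to Y$ of degree $n<d-2$. So Theorem \ref{theorem MAPS} fails for $d=2n$, even for Fano targets. Any extension of Theorems \ref{theorem ODD} and \ref{theorem EVEN} to this degree would in particular imply the irrationality of all these double covers.
\end{example}

\end{document}
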